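\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\fm{{\mathfrak m}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fd{{\mathfrak d}}
\def\Hom{\operatorname{Hom}}
\def\uHom{\operatorname{\underline{Hom}}}
\def\uExt{\operatorname{\underline{Ext}}}
\def\RuHom{\operatorname{{\bf R}\underline{Hom}}}
\def\Tor{\operatorname{Tor}}
\def\HH{\operatorname{HH}}
\def\Der{\operatorname{Der}}
\def\uCM{\underline{\operatorname{CM}}}
\def\Proj{\operatorname{Proj}}
\def\Ku{\operatorname{Ku}}
\def\SL{\operatorname{SL}}
\def\thick{\operatorname{thick}}
\def\tr{\operatorname{tr}}
\def\id{\operatorname{id}}
\def\coh{\operatorname{coh}}
\def\fmod{\operatorname{mod}}
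\newcommand{\lotimes}{\otimes^{\bf L}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{setting}[lemma]{Setting}
\numberwithin{equation}{section}

\begin{document}

\title[Reconstruction of Gorenstein Singularities]
{Reconstruction of Gorenstein Singularities from Stable Categories of Maximal Cohen-Macaulay Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The stable category of maximal Cohen-Macaulay modules is a basic invariant of a Gorenstein singularity.
Hua and Keller showed that, as a dg category, it determines an isolated hypersurface singularity of given dimension.
This paper proves a reconstruction theorem in arbitrary codimension.
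Namely, if two homogeneous Gorenstein isolated singularities of regularity at least three have dg equivalent stable categories, then they are isomorphic, except possibly when they are hypersurfaces or cones over divisors in varieties of minimal degree.
All complete intersections of codimension at least two are covered, apart from intersections of two quadrics.
A graded version gives a categorical Torelli theorem for Fano varieties of small index, and recovers a Gorenstein isolated quotient singularity of large dimension from its graded stable category with the degree shift.
\end{abstract}

\section{Introduction}

A Gorenstein ring $R$ has a triangulated category attached to it, the stable category $\uCM(R)$ of maximal Cohen-Macaulay modules. If $R$ is graded, there is also a graded version $\uCM^{\ZZ}(R)$.
Much work has gone into computing these categories.
For a Gorenstein isolated quotient singularity, Iyama and Takahashi \cite{IT} identified $\uCM^{\ZZ}(R)$ with the derived category of a finite dimensional algebra, and Mori and Ueyama \cite{MU} extended this to noncommutative quotient singularities.
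For the cone over a Fano variety $X$, Orlov \cite{O} identified it with a semiorthogonal component of $\cD^b(\coh X)$.

These descriptions lead to the converse question: does the stable category determine the singularity?
Kn\"orrer periodicity \cite{Kn} shows that it does not determine the dimension of a hypersurface. For hypersurfaces of fixed dimension there is a complete answer.

\begin{theorem}\textnormal{\cite{HK}} \label{thm.HK}
Let $f,g\in {\mathbb C}[[x_1,\dots,x_n]]$ define isolated hypersurface singularities $R$ and $R'$.
If $\uCM(R)$ and $\uCM(R')$ are equivalent as dg categories, then $R\cong R'$.
\end{theorem}

Kalck \cite{Ka1} classified the dg equivalences between hypersurfaces of different dimensions. He also showed that non-Gorenstein rings can have unexpected singular equivalences \cite{Ka2}.
Graded counterparts of Theorem \ref{thm.HK} are known as categorical Torelli theorems for hypersurfaces (see \cite{HR}, \cite{P}, \cite{LZ}).
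All of these reconstruction results identify Hochschild cohomology with a Jacobian or Tyurina algebra, and so depend on having a single equation.
The aim of this paper is to go beyond hypersurfaces.

Throughout, $k$ is an algebraically closed field of characteristic $0$.
By a \emph{homogeneous Gorenstein isolated singularity} we mean a singular Gorenstein ring which is the homogeneous coordinate ring of a smooth nondegenerate variety $X\subset \PP^{n-1}$ of positive dimension.
If $R$ is such a ring, of dimension $d$ and Gorenstein parameter $\ell$, then its Castelnuovo-Mumford regularity is $r=d-\ell$.
We have $r=1$ only for quadrics, and $r=2$ only for elliptic normal curves and del Pezzo varieties.
We denote by $\widehat R$ the completion of $R$ at the vertex.
Here is our main result.

\begin{theorem} {\rm (Theorem \ref{thm.main})} \label{Ithm1}
Let $R$ and $R'$ be homogeneous Gorenstein isolated singularities of regularity at least $3$.
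Assume that one of the following holds.
\begin{enumerate}
\item $R$ is a complete intersection of codimension at least $2$.
\item $R$ is not a hypersurface, and $\Proj R$ is not a divisor in a variety of minimal degree.
\end{enumerate}
If $\uCM(\widehat R)$ and $\uCM(\widehat{R'})$ are equivalent as dg categories, then $R\cong R'$ as graded algebras.
\end{theorem}

The equivalence is not assumed to respect the gradings or any module structure, and the dimensions of $R$ and $R'$ are not assumed to be equal.
For graded stable categories we obtain the following result.

\begin{theorem} {\rm (Theorem \ref{thm.gr})} \label{Ithm2}
Let $R$ and $R'$ be homogeneous Gorenstein isolated singularities, and suppose that $R$ is defined by equations of degree at most $\delta$.
Let $\Psi:\uCM^{\ZZ}(R)\to\uCM^{\ZZ}(R')$ be a dg equivalence.
\begin{enumerate}
\item If $\delta<r$ and $\Psi$ commutes with the degree shift, then $R\cong R'$.
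\item If $R$ and $R'$ have the same dimension and Gorenstein parameter, and $\delta\leq m|\ell|<r$ for some integer $m\geq 2$, then $\Proj R\cong \Proj R'$.
\end{enumerate}
\end{theorem}

The second part is an analogue for stable categories of the reconstruction theorem of Bondal and Orlov.
It implies that a projectively normal Fano variety whose index and equations are small compared with its dimension is determined by the orthogonal of $\cO_X,\dots,\cO_X(\ell-1)$ in $\cD^b(\coh X)$ (Corollary \ref{cor.Fano}).
Beyond hypersurfaces, results of this type were known to us only for particular families, such as the Fano threefolds treated in \cite{JLZ}.
For the rings studied in \cite{IT}, we show that $k[x_1,\dots,x_d]^G$ is recovered from its graded stable category and the degree shift when $|G|<d/2$ (Corollary \ref{cor.quot}).

There are two steps in the proof.
The first is to show that $R$ maps to the Hochschild cohomology $\HH^0$ of its stable category, bijectively in degrees less than $r-1$ and injectively in degrees less than $r$ (Corollary \ref{cor.low}).
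For a hypersurface, the equation has degree $r+1$ and is not seen in this range.
In higher codimension, Gorenstein duality and a theorem of Green force the equations into the range in all but a few cases (Lemma \ref{lem.deg}).
The second step is to recover the grading of $\HH^0$ from the ungraded category.
We do this by comparing the Euler classes of $R$ and $R'$ in the Lie algebra $\HH^1$ (Proposition \ref{prop.grading}).

The exact sequence used in the first step is a graded form of Keller's description of the Hochschild cohomology of a singularity category \cite{Ke2}, combined with Buchweitz's sequence for Tate cohomology \cite{B}.
We prove it directly, because we need twisted coefficients and compatibility with derivations.
The idea of reconstructing from natural transformations $\id\to(j)$ comes from \cite{HR}, and our vanishing estimate is in the spirit of \cite{Ku}.

We do not settle the case of regularity $2$, nor that of divisors in varieties of minimal degree other than quadrics (for example, trigonal canonical curves of genus at least $5$).
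Our proofs use dg structures, and say nothing about equivalences which are only known to be triangulated.

\subsection{Terminologies and Notations}
Unadorned tensor products are over $k$.
A complex of graded modules has a cohomological degree and an internal degree. We call the latter the \emph{weight}, and write $M_j$ for the part of weight $j$.
As in \cite{MU}, $M(n)_j=M_{n+j}$ and $\uHom(M,N)=\bigoplus_j\Hom(M,N(j))$, and similarly for $\uExt$ and $\RuHom$.

A graded dg category is a dg category whose morphism complexes carry a weight grading.
For such a category $\cA$ and a graded dg bimodule $\cN$, we denote by $C^*(\cA,\cN)$ the direct sum over $j\in \ZZ$ of the complexes of Hochschild cochains of weight $j$.
It computes $\RuHom_{\cA^e}(\cA,\cN)$, and its cohomology is denoted by $\HH^*(\cA,\cN)$.
We write $\HH^*(\cA)=\HH^*(\cA,\cA)$.

By \cite{B}, the stable category is the quotient of the bounded derived category by the perfect complexes. We give it the dg structure of the dg quotient \cite{Dr}.
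A dg equivalence means an isomorphism in the homotopy category of dg categories.
It commutes with the shift $(s)$ if the two composites are isomorphic as quasi-functors.
When two rings $R$ and $R'$ are considered, the invariants of $R'$ are marked with a prime.

\section{Algebras to Study}

In this section, we collect the facts about Gorenstein rings that we need, and construct a dg algebra which generates the stable category.

\subsection{Gorenstein Isolated Singularities}

\begin{setting} \label{set}
We fix the following setting.
\begin{enumerate}
\item $R=\bigoplus_{j\in\NN}R_j$ is a finitely generated commutative graded algebra with $R_0=k$, and $\fm=R_{\geq 1}$.
\item The integers $j$ with $R_j\neq0$ have greatest common divisor $1$, and $w$ is the smallest positive one.
\item $R$ is Gorenstein of dimension $d\geq 2$ and Gorenstein parameter $\ell$, so $\RuHom_R(k,R)\cong k(\ell)[-d]$.
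\item The singular locus of $R$ is $\{\fm\}$. In particular, $R$ is a normal domain.
\end{enumerate}
We call $R$ homogeneous if it is generated by $R_1$.
In this case, we write $R=S/I$ where $S$ is the polynomial algebra on $R_1$, and put $n=\dim_kR_1$, $c=n-d$ and $r=d-\ell$.
\end{setting}

Recall that a nondegenerate projective variety has minimal degree if its degree is its codimension plus one.

\begin{lemma} \label{lem.deg}
In Setting \ref{set}, assume that $R$ is homogeneous with $c\geq2$ and $r\geq 3$.
Then $I$ is generated in degrees less than $r$ in each of the following cases.
\begin{enumerate}
\item $R$ is a complete intersection which is not of type $(2,m)$ for any $m$.
\item $X=\Proj R$ is not a divisor in a variety of minimal degree.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the type is $(m_1,\dots,m_c)$ with $2\leq m_1\leq\dots\leq m_c$, then $r=\sum_i(m_i-1)$. So $m_c<r$ as soon as $\sum_{i<c}(m_i-1)\geq2$.

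(2) The minimal free resolution of $R$ over $S$ is self-dual and ends with $S(-c-r)$. Thus $\Tor_1^S(R,k)_j$ is dual to $\Tor^S_{c-1}(R,k)_{c+r-j}$.
Since $\Tor^S_{c-1}(R,k)$ lies in weights at least $c$, a minimal generator of $I$ of degree at least $r$ can exist only if $\Tor^S_{c-1}(R,k)_c\neq0$.
By Green's $K_{p,1}$ theorem \cite[Theorem 3.c.1]{Gr}, this implies that either $\deg X\leq c+2$, or $X$ lies on a variety of minimal degree of dimension $\dim X+1$.
The $h$-vector of $R$ is $(1,c,\dots,c,1)$ with $r+1\geq4$ entries, so $\deg X\geq 2c+2$. Hence the first alternative does not occur.
\end{proof}

The category $\uCM(\widehat R)$ has Serre functor $[d-1]$, and $\uCM^{\ZZ}(R)$ has Serre functor $(-\ell)[d-1]$ (see \cite{AR}, \cite{IT}).
By \cite{HI}, the latter identification also holds at the level of dg bimodules.

\begin{lemma} \label{lem.Serre}
Let $R$ and $R'$ be as in Setting \ref{set}, and assume that $R$ is not a hypersurface.
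\begin{enumerate}
\item If $\uCM(\widehat R)\cong\uCM(\widehat{R'})$, then $d=d'$.
\item If there is an equivalence $\uCM^{\ZZ}(R)\cong\uCM^{\ZZ}(R')$ commuting with $(1)$, then $d=d'$ and $\ell=\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the uniqueness of Serre functors, $k[d-d']\cong k$ in case (1), and $k(\ell'-\ell)[d-d']\cong k$ in case (2).
If $d\neq d'$, then the Betti numbers of $k$ are bounded, so $R$ is a hypersurface \cite[Section 8.1]{Av}. Hence $d=d'$.
In case (2), a high syzygy of $k$ is then isomorphic to its shift by $\ell'-\ell$, so $\ell=\ell'$.
\end{proof}

\subsection{DG Endomorphism Algebras}

We work in Setting \ref{set}. Although $R$ is commutative, we distinguish left and right actions, and write $R^e=R\otimes R$.
Let $P\to R$ be the normalized bar resolution, with $P^{-m}=R\otimes\fm^{\otimes m}\otimes R$.
For $t\in\NN$, the bimodules $R\otimes(\fm^{\otimes m})_{\leq t}\otimes R$ form a subcomplex $P_{\leq t}$, which is a bounded complex of finitely generated free bimodules.
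We put
$$F=k\otimes_RP,\qquad F^*=\uHom_R(F,R),\qquad E=\uHom_R(F,F).$$
Thus $F$ is a free resolution of the right module $k$, and $H^*(E)=\uExt^*_R(k,k)$ lies in nonpositive weights.

Let $\cB$ be the graded dg category whose two objects are the complexes of right modules $R$ and $F$.
Let $\Gamma$ be the endomorphism algebra of $F$ in the Drinfeld quotient of $\cB$ by the object $R$.
By the construction of this quotient \cite{Dr}, $E$ is a dg subalgebra of $\Gamma$, and there is a triangle of $E$-bimodules
\begin{equation} \label{eq.tri}
\cM:=F\otimes_RP\otimes_RF^*\longrightarrow E\longrightarrow\Gamma\longrightarrow\cM[1],
\end{equation}
whose first map is given by composition.

Every maximal Cohen-Macaulay module $M$ has a stable endomorphism ring of finite length. If a system of parameters $\underline x$ annihilates this ring, then $M$ is a direct summand of a shift of $M/\underline xM$ in the stable category (cf.\ \cite{KMV}).
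It follows that $k$ generates $\uCM(\widehat R)$, and that the objects $k(i)$ generate $\uCM^{\ZZ}(R)$.
So $\uCM(\widehat R)$ is Morita equivalent to $\Gamma$ with the weights forgotten. Likewise, $\uCM^{\ZZ}(R)$ is Morita equivalent to the dg category $\widetilde\Gamma$ with objects $i\in\ZZ$ and morphism complexes $\widetilde\Gamma(i,j)=\Gamma_{j-i}$.
Each $H^i(\Gamma)$ is finite dimensional.

The argument for the next lemma is the usual one for proxy-small objects \cite{DGI}.

\begin{lemma} \label{lem.C}
Let $C$ be the cone of the evaluation map $F^*\lotimes_EF\to R$ of $R$-bimodules. Then the following hold.
\begin{enumerate}
\item $k\lotimes_RC=0$ and $C\lotimes_Rk=0$.
\item $\RuHom_{R^e}(C,M)=0$ for every bounded complex $M$ of graded bimodules which vanishes in all sufficiently low weights.
\item $\HH^*(\Gamma,\cN)\to\HH^*(E,\cN)$ is bijective for every graded dg $\Gamma$-bimodule $\cN$.
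\end{enumerate}
\end{lemma}

\begin{proof}
(1) The composition map
$$\RuHom_R(F,Y)\lotimes_E\RuHom_R(X,F)\to\RuHom_R(X,Y)$$
is an isomorphism if $X$ or $Y$ is a shift of $F$. Hence it is an isomorphism if $X$ or $Y$ lies in $\thick\{k(i)\}_{i\in\ZZ}$.
The Koszul complex $K$ on homogeneous generators of $\fm$ is perfect and lies in this subcategory.
Taking $(X,Y)=(R,K)$ and $(K,R)$, we get $K\otimes_RC=0$ and $C\otimes_R\uHom_R(K,R)=0$.
The claim follows because $k\otimes_RK$ and $\uHom_R(K,k)$ have $k$ as a direct summand.

(2) Consider the left module structures. By (1), $\RuHom_R(C,N)=0$ whenever $\fm N=0$, so this also holds for $N=M/M_{\geq t}$.
The tower $\{M/M_{\geq t}\}_t$ is eventually constant in each weight, so its homotopy limit is $M$.
Thus $\RuHom_R(C,M)=0$, and $\RuHom_{R^e}(C,M)\cong\RuHom_{R^e}(R,\RuHom_R(C,M))=0$.

(3) By (\ref{eq.tri}), $F^*\lotimes_E\Gamma\cong C\lotimes_RF^*$. This vanishes by (1), since $F^*\cong k(\ell)[-d]$ as a left $R$-module.
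So $\cM\lotimes_E\Gamma=0$, and $\Gamma\lotimes_E\Gamma\cong\Gamma$ by (\ref{eq.tri}) again.
The claim follows by adjunction.
\end{proof}

\section{Hochschild Cohomology of Stable Categories}

In this section, we compare the Hochschild cohomology of $\Gamma$ with that of $R$. We continue to work in Setting \ref{set}.

\subsection{Restriction Maps}

For a complex $M$ of graded $R$-bimodules, we define a $\cB$-bimodule $\widetilde M$ by
$$\widetilde M(X,Y)=\uHom_R(X,Y\otimes_RM).$$
Its restriction to the object $R$ is $M$. We also denote its restriction to the object $F$ by $\widetilde M$, so that $\widetilde R=E$.

\begin{proposition} \label{prop.res}
Let $M$ be a bounded complex of graded bimodules which are free as left modules and vanish in all sufficiently low weights. Then the restriction maps
$$C^*(R,M)\longleftarrow C^*(\cB,\widetilde M)\longrightarrow C^*(E,\widetilde M)$$
are quasi-isomorphisms.
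\end{proposition}

\begin{proof}
For $Y\in\cB$, put $Y^*=\uHom_R(Y,R)$. The map $Y\otimes_RM\to\RuHom_R(Y^*,M)$ is an isomorphism. This is clear for $Y=R$, and for $Y=F$ it follows from Gorenstein biduality for $k$.
Hence $\widetilde M(X,Y)\cong\RuHom_{R^e}(Y^*\otimes X,M)$.
For a full subcategory $\cA\subset\cB$, adjunction now gives
$$C^*(\cA,\widetilde M)\cong\RuHom_{R^e}(U_{\cA},M),\qquad U_{\cA}:=\cB(-,R)\lotimes_{\cA}\cB(R,-),$$
compatibly with inclusions of subcategories.
If $R\in\cA$, then $U_{\cA}\cong R$ by Yoneda's lemma. This proves the claim for the first map.
If $\cA=\{F\}$, then $U_{\cA}=F^*\lotimes_EF$, so the claim for the second map is Lemma \ref{lem.C} (2).
\end{proof}

\begin{lemma} \label{lem.wt}
If $\cN$ is a graded dg $E$-bimodule such that $H^*(\cN)$ lies in weights greater than $j$, then $\HH^*(E,\cN)_j=0$.
\end{lemma}

\begin{proof}
The complex $C^*(E,\cN)_j$ has a complete filtration whose quotients are shifts of $\uHom_k(E^{\otimes m},\cN)_j$. These are acyclic because $H^*(E)$ lies in nonpositive weights.
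\end{proof}

\subsection{An Exact Sequence}

We need two systems of coefficients $(L,\theta)$. One is $L=k$ with $\theta=\id$. The other is the space $L=k^{\ZZ}$ of all functions on $\ZZ$, with $\theta$ the translation.
For a graded bimodule $N$ over $R$, $E$ or $\Gamma$, we define $N^L=N\otimes L$ with the actions
$$a(x\otimes\lambda)b=axb\otimes\theta^{j}(\lambda)\qquad\text{for $b$ of weight $j$}.$$

Since $R$ and $R^e$ are Gorenstein, $\uExt^i_{R^e}(R,R^e)=0$ for $i\neq d$, and
$$\omega^{-1}:=\uExt^d_{R^e}(R,R^e)\cong R(\ell).$$
We put
$$N_m^L=H^{-m}(\omega^{-1}\otimes_{R^e}P^L).$$
This is a subquotient of $\omega^{-1}\otimes\fm^{\otimes m}\otimes L$, so
\begin{equation} \label{eq.N}
(N^L_m)_j=0\quad\text{for } j<mw-\ell.
\end{equation}
For $L=k$ we write $N_m$, which is $\HH_m(R)\otimes_R\omega^{-1}$.

Let $\fg=\Der(R)_0$ be the Lie algebra of derivations of weight $0$.
It acts on $P$ and $F$ by the Leibniz rule, and on the morphism complexes of $\cB$ by commutators.
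Therefore it acts on $\Gamma$ by derivations, and on all the cochain complexes above by Lie derivatives.

\begin{theorem} \label{thm.les}
There is a long exact sequence of graded vector spaces
$$\cdots\to N^L_{d-i}\to\HH^i(R,R^L)\to\HH^i(\Gamma,\Gamma^L)\to N^L_{d-i-1}\to\cdots.$$
If $L=k$, then it is $\fg$-equivariant, and the maps $N_{d-i}\to\HH^i(R)$ are $R$-linear.
\end{theorem}

\begin{proof}
We twist (\ref{eq.tri}) by $L$ and apply $\HH^*(E,-)$. It remains to identify the three terms.

By Lemma \ref{lem.C} (3), $\HH^*(E,\Gamma^L)\cong\HH^*(\Gamma,\Gamma^L)$.

For $M=R$ or $M=P_{\leq t}$, there is a map of bimodules $(\widetilde M)^L\to\widetilde{M^L}$ which sends $\phi\otimes\lambda$ to the map $x\mapsto\phi(x)\otimes\theta^{j}(\lambda)$, where $x$ has weight $j$.
It is a quasi-isomorphism, because $k$ has a resolution by finitely generated free modules and $F\otimes_RM$ has bounded cohomology.
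So Proposition \ref{prop.res} gives $\HH^*(E,E^L)\cong\HH^*(R,R^L)$.

Now put $\cM_t=F\otimes_RP_{\leq t}\otimes_RF^*$.
The natural map $\cM_t\to\widetilde{P_{\leq t}}$ is a quasi-isomorphism: this reduces to the free bimodule $R^e$, for which both sides compute $\RuHom_R(k,R)$.
By Proposition \ref{prop.res}, and since $P_{\leq t}^L$ is a bounded complex of free bimodules,
$$\HH^i(E,\cM_t^L)\cong\HH^i(R,P^L_{\leq t})\cong H^{i-d}(\omega^{-1}\otimes_{R^e}P^L_{\leq t}).$$
In weights $j\leq t-\ell$, the right hand side is $N^L_{d-i}$.
The quotient $\cM/\cM_t$ has an increasing exhaustive filtration whose quotients are shifts of $F\otimes(\fm^{\otimes m})_{>t}\otimes F^*$, so its cohomology lies in weights greater than $t-\ell$.
By Lemma \ref{lem.wt}, the left hand side is therefore $\HH^i(E,\cM^L)$ in weights $j\leq t-\ell$.
Letting $t$ grow, we get $\HH^i(E,\cM^L)\cong N^L_{d-i}$, and the exact sequence follows.

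Let $L=k$. Each chain map used above is a restriction of cochains, a truncation, or is induced by multiplication and composition. All of these commute with Lie derivatives, so the sequence is $\fg$-equivariant.
Finally, the maps $N_{d-i}\to\HH^i(R)$ are induced by the bimodule maps $P_{\leq t}\to R$, so they are $R$-linear.
\end{proof}

Multiplication by $x\in R_j$ is a Hochschild $0$-cocycle of weight $j$ on $\cB$ and on its quotient. This defines a graded algebra homomorphism $R\to\HH^0(\Gamma)$, and maps
$$\rho:R\to\HH^0(\Gamma,\Gamma^L)$$
by means of the constant function $1\in L$.

\begin{corollary} \label{cor.low}
The map $\rho$ is injective in weights less than $dw-\ell$, and bijective in weights less than $(d-1)w-\ell$.
In particular, if $R$ is homogeneous, then $\rho$ is injective in weights less than $r$ and bijective in weights less than $r-1$.
\end{corollary}

\begin{proof}
An element $z\in R\otimes L$ lies in $\HH^0(R,R^L)$ if and only if $x(z-\theta^jz)=0$ for all $j$ and all $x\in R_j$.
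Since $R$ is a domain whose weights have greatest common divisor $1$, this means that $\theta z=z$. Hence $\HH^0(R,R^L)=R$.
The cocycle on $\cB$ given by $x\in R$ restricts to multiplication by $x$ on both objects, so the map $\HH^0(R,R^L)\to\HH^0(\Gamma,\Gamma^L)$ of Theorem \ref{thm.les} is $\rho$.
Thus there is an exact sequence
\begin{equation} \label{eq.zero}
N_d^L\longrightarrow R\overset{\rho}{\longrightarrow}\HH^0(\Gamma,\Gamma^L)\longrightarrow N^L_{d-1},
\end{equation}
and the result follows from (\ref{eq.N}).
\end{proof}

\section{Stable Categories of Graded Maximal Cohen-Macaulay Modules}

In this section, we reconstruct $R$, or a Veronese subalgebra $R^{(s)}=\bigoplus_jR_{sj}$, from $\uCM^{\ZZ}(R)$. Weights in $R^{(s)}$ are always measured in $R$.

\subsection{Natural Transformations}

\begin{definition}
Let $\cT$ be a dg category and $\Phi$ a dg autoequivalence. We define
$$Z(\cT,\Phi)=\bigoplus_{j\in\NN}\Hom(\id,\Phi^j),$$
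where morphisms are taken in the derived category of $\cT$-bimodules.
This is a graded algebra, with product $zz'=\Phi^{j'}(z)\circ z'$ for $z'$ of degree $j'$.
\end{definition}

Up to isomorphism, this algebra depends only on the pair $(\cT,\Phi)$ up to dg equivalence.
We put $Z(R)=Z(\uCM^{\ZZ}(R),(1))$, so that $Z(\uCM^{\ZZ}(R),(s))=Z(R)^{(s)}$.
Multiplication by elements of $R$ gives a graded algebra homomorphism $R\to Z(R)$.

\begin{lemma} \label{lem.Z}
In Setting \ref{set}, $Z(R)_j\cong\HH^0(\Gamma,\Gamma^L)_j$ for $L=k^{\ZZ}$. Under this isomorphism, the homomorphism $R\to Z(R)$ is $\rho$.
\end{lemma}

\begin{proof}
By Morita invariance, $Z(R)_j$ is the zeroth Hochschild cohomology of $\widetilde\Gamma$ with coefficients in the bimodule given by $(j)$.
A cochain for this bimodule is a family of cochains of weight $j$ on $\Gamma$, one for each choice of the initial object $i\in\ZZ$.
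In other words, it is a cochain of weight $j$ on $\Gamma$ with values in the bimodule $\Gamma^{\ZZ}$ of homogeneous functions $\ZZ\to\Gamma$, in which the right action of an element of weight $p$ also translates the argument by $p$.
The inclusion $\Gamma^L\to\Gamma^{\ZZ}$ is a quasi-isomorphism because each $H^i(\Gamma)$ is finite dimensional.
Multiplication by $x\in R$ is the constant family with value $x$.
\end{proof}

\begin{proposition} \label{prop.rec}
Let $R$ and $R'$ be as in Setting \ref{set} with $d=d'$ and $\ell=\ell'$, and put $v=\min\{w,w'\}$.
Assume that
\begin{enumerate}
\item $R^{(s)}$ and $R'^{(s)}$ are generated in weights less than $(d-1)v-\ell$, and
\item the relations among minimal generators of $R^{(s)}$ are generated in weights less than $dv-\ell$.
\end{enumerate}
If there is a dg equivalence $\uCM^{\ZZ}(R)\cong\uCM^{\ZZ}(R')$ commuting with $(s)$, then $R^{(s)}\cong R'^{(s)}$ as graded algebras.
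\end{proposition}

\begin{proof}
We identify $Z(R)^{(s)}$ with $Z(R')^{(s)}$, and apply Corollary \ref{cor.low} to both rings through Lemma \ref{lem.Z}.
For each minimal generator $x_i$ of $R^{(s)}$, there is a unique $x_i'\in R'^{(s)}$ with $\rho'(x'_i)=\rho(x_i)$.
If $f$ is one of the defining relations, then $\rho'(f(x'))=\rho(f(x))=0$, so $f(x')=0$ by (2).
We obtain a homomorphism $\phi:R^{(s)}\to R'^{(s)}$ with $\rho'\phi=\rho$.
It is bijective in weights less than $(d-1)v-\ell$, hence surjective by (1).
A surjection between domains of the same dimension is an isomorphism.
\end{proof}

\subsection{Reconstruction}

\begin{theorem} \label{thm.gr}
Let $R$ and $R'$ be homogeneous rings as in Setting \ref{set}, and suppose that $I$ is generated in degrees at most $\delta$.
Let $\Psi:\uCM^{\ZZ}(R)\to\uCM^{\ZZ}(R')$ be a dg equivalence.
\begin{enumerate}
\item If $\delta<r$ and $\Psi$ commutes with $(1)$, then $R\cong R'$.
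\item If $d=d'$, $\ell=\ell'$ and $\delta\leq m|\ell|<r$ for some integer $m\geq2$, then $R^{(|\ell|)}\cong R'^{(|\ell|)}$. In particular, $\Proj R\cong\Proj R'$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) A hypersurface has an equation of degree $r+1$, so $R$ is not one. By Lemma \ref{lem.Serre}, $d=d'$ and $\ell=\ell'$.
Since $2\leq\delta<r$, Proposition \ref{prop.rec} applies with $s=1$.

(2) Put $s=|\ell|$, which is nonzero because $\delta\geq2$.
Any dg equivalence commutes with the Serre bimodule $(-\ell)[d-1]$, so $\Psi$ commutes with $(s)$.
Both Veronese algebras are generated in weight $s$, and $2s<r$ implies $s<r-1$.
The algebra $S^{(s)}$ is defined by relations of weight $2s$, and the ideal $I^{(s)}$ is generated in weights at most $ms$.
So Proposition \ref{prop.rec} applies.
\end{proof}

Let $X\subset\PP^{n-1}$ be a smooth nondegenerate projectively normal variety with $\omega_X\cong\cO_X(-\ell)$ for some $\ell>0$, and $X\neq\PP^{n-1}$.
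By Kodaira vanishing, its coordinate ring $R$ is as in Setting \ref{set}, with $r=\dim X+1-\ell$.
By \cite{O}, the subcategory
$$\Ku(X):=\langle\cO_X,\dots,\cO_X(\ell-1)\rangle^{\perp}\subset\cD^b(\coh X)$$
is dg equivalent to $\uCM^{\ZZ}(R)$. So Theorem \ref{thm.gr} (2) gives the following result.

\begin{corollary} \label{cor.Fano}
Let $X$ and $X'$ be Fano varieties as above, with the same dimension and the same $\ell$.
Suppose that, for some integer $m\geq2$ with $(m+1)\ell\leq\dim X$, the ideal of $X$ is generated in degrees at most $m\ell$.
If $\Ku(X)$ and $\Ku(X')$ are dg equivalent, then $X\cong X'$.
\end{corollary}

For $\ell=1$ and $\dim X\geq 3$, Lemma \ref{lem.deg} shows that the hypothesis on the ideal holds unless $X$ is a divisor in projective space or in another variety of minimal degree.

We now turn to quotient singularities. Let $S=k[x_1,\dots,x_d]$, and let $G\leq\SL(d,k)$ be a nontrivial finite subgroup acting freely outside the origin.
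To be in Setting \ref{set}, we divide the degrees in $S^G$ by their greatest common divisor.

\begin{corollary} \label{cor.quot}
Let $G,G'\leq\SL(d,k)$ be two such groups, both of order less than $d/2$.
If there is a dg equivalence $\uCM^{\ZZ}(S^G)\cong\uCM^{\ZZ}(S^{G'})$ commuting with $(1)$, then $S^G\cong S^{G'}$.
\end{corollary}

\begin{proof}
We have $d\geq5$. The ring $S^G$ is not a hypersurface, since its punctured spectrum is not simply connected.
Let $g$ and $g'$ be the two greatest common divisors. Then $\ell=d/g$ and $\ell'=d/g'$, so $g=g'$ by Lemma \ref{lem.Serre}.
We may therefore check the inequalities of Proposition \ref{prop.rec} in the grading of $S$.
There are no invariants of degree $1$, so the two bounds are at least $d-2$ and $d$ respectively.
By Noether's bound, the generators have degree less than $d/2$, which is less than $d-2$.
By \cite{De}, the relations are generated in degrees at most $2|G|<d$.
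\end{proof}

\section{Stable Categories of Maximal Cohen-Macaulay Modules}

In this section, $R$ is homogeneous and $L=k$. Our goal is to recover $R$ from the ungraded category $\uCM(\widehat R)$.

\subsection{Recovering the Grading}

\begin{lemma} \label{lem.ungr}
With its weights forgotten, $\HH^*(\Gamma)$ is isomorphic as a Gerstenhaber algebra to the Hochschild cohomology of $\uCM(\widehat R)$. Moreover, each $\HH^i(\Gamma)$ is finite dimensional.
\end{lemma}

\begin{proof}
The dg category $\cD^b(\fmod R)$ is homologically smooth \cite{Lu}, so the same is true of its quotient by the perfect complexes. That quotient is generated by $k$, so $\Gamma$ is compact as an ungraded bimodule.

Write $\Gamma$ as a filtered homotopy colimit of compact graded bimodules. The identity of $\Gamma$ factors through one of them by an ungraded map. Taking the component of weight $0$, we see that $\Gamma$ is also compact as a graded bimodule.
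Hence the inclusion of $C^*(\Gamma,\Gamma)$ into the ungraded Hochschild complex is a quasi-isomorphism.
Compactness also shows that $\HH^i(\Gamma)$ is finite dimensional, since each $H^p(\Gamma)$ is.
Finally, the Gerstenhaber structure is Morita invariant \cite{Ke1}.
\end{proof}

We put $\fh=\HH^1(\Gamma)$, a graded Lie algebra which acts on each $\HH^i(\Gamma)$ by the bracket.
An element $\xi\in\fg$ gives a derivation of $\Gamma$, and hence a class in $\fh_0$. The bracket with this class is the Lie derivative along $\xi$.
In particular, the Euler derivation $\epsilon\in\fg$ acts on $\HH^i(\Gamma)_j$ as multiplication by $j$.

\begin{lemma} \label{lem.h}
If $r\geq3$, then $\fh_j=0$ for $j<0$, and the map $\fg\to\fh_0$ is bijective.
\end{lemma}

\begin{proof}
By (\ref{eq.N}), $N_{d-1}$ and $N_{d-2}$ vanish in weights less than $r-2$. So Theorem \ref{thm.les} gives $\fh_j\cong\Der(R)_j$ for $j\leq0$.
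Clearly $\Der(R)_j=0$ for $j<-1$.
A nonzero derivation of weight $-1$ is a partial derivative on $S$ which preserves $I$. In characteristic $0$, this makes $R$ a polynomial extension of a singular ring, which contradicts Setting \ref{set} (4).
Hence $\fh_j=0$ for $j<0$, and $\dim\fh_0=\dim\fg$.
The map $\fg\to\fh_0$ is injective, because $\fg$ acts faithfully on $R_1\cong\HH^0(\Gamma)_1$.
\end{proof}

For $\xi\in\fg$, let $\alpha(\xi)$ be the scalar by which $\xi$ acts on the one dimensional space $\uExt^d_R(k,R)$. Thus $\alpha(\epsilon)=-\ell$.
The next lemma shows that $\alpha$ can be read off from Hochschild cohomology.

\begin{lemma} \label{lem.trace}
Let $\xi\in\fg$.
\begin{enumerate}
\item $\xi$ acts on the generator of $\omega^{-1}$ by $\alpha(\xi)$.
\item For $m>d$, put $V_m=\HH^{d-1-m}(\Gamma)\oplus\HH^{d+m}(\Gamma)$. Then $\tr(\xi\,|\,V_m)=\alpha(\xi)\dim V_m$.
\item $V_m\neq0$ for some $m>d$.
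\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\uExt^i_{R^e}(R,k\otimes R)\cong\uExt^i_R(k,R)$, which vanishes for $i\neq d$.
Filtering $\fm\otimes R$ by the subbimodules $R_{\geq t}\otimes R$, we get $\uExt^{d+1}_{R^e}(R,\fm\otimes R)=0$.
So the natural map $\omega^{-1}\to\uExt^d_R(k,R)$ is surjective.

(2) For $q>d$, the module $\HH_q(R)$ is supported on the singular locus, so it has finite length.
By Theorem \ref{thm.les},
$$\HH^{d-1-m}(\Gamma)\cong\HH_m(R)\otimes_R\omega^{-1},\qquad\HH^{d+m}(\Gamma)\cong\HH^{d+m}(R).$$
Consider the spectral sequence $\uExt^p_R(\HH_q(R),R)\Rightarrow\HH^{p+q}(R)$.
Its terms vanish for $p>d$, and also for $p<d<q$. Hence $\HH^{d+m}(R)\cong\uExt^d_R(\HH_m(R),R)$.
This isomorphism is equivariant for the algebraic group of graded automorphisms of $R$, and therefore for its Lie algebra $\fg$.

Put $h=\dim\HH_m(R)$ and $\tau=\tr(\xi\,|\,\HH_m(R))$.
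The functor $\uExt^d_R(-,R)$ is exact on modules of finite length. Filtering $\HH_m(R)$ by powers of $\fm$ and using (1), we see that both summands of $V_m$ have dimension $h$, and that the traces on them are $h\alpha(\xi)+\tau$ and $h\alpha(\xi)-\tau$.

(3) Since $R$ is not smooth, $\HH_m(R)\neq0$ for infinitely many $m$ by \cite{AV}.
\end{proof}

\begin{proposition} \label{prop.grading}
Let $R$ and $R'$ be homogeneous rings as in Setting \ref{set} with $r,r'\geq3$, and assume that $R$ is not a hypersurface.
If $\uCM(\widehat R)$ and $\uCM(\widehat{R'})$ are dg equivalent, then $d=d'$, $\ell=\ell'$, and $\HH^0(\Gamma)\cong\HH^0(\Gamma')$ as graded algebras.
\end{proposition}

\begin{proof}
We have $d=d'$ by Lemma \ref{lem.Serre}.
By Lemma \ref{lem.ungr}, we may identify $\HH^*(\Gamma)$ with $\HH^*(\Gamma')$ as Gerstenhaber algebras. Subscripts will refer to the weights coming from $R$.
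By Lemma \ref{lem.h}, the Euler class of $R'$ can be written as
$$\epsilon'=\xi+\xi_+,\qquad\xi\in\fg,\quad\xi_+\in\fh_{>0}.$$
So $\epsilon'$ preserves the filtration of $\HH^i(\Gamma)$ by the subspaces $\HH^i(\Gamma)_{\geq j}$, and acts as $\xi$ on the associated graded space.
In particular, $\xi$ is diagonalizable on $\HH^i(\Gamma)$, and it has the same eigenvalues as $\epsilon'$, with the same multiplicities.
Applying Lemma \ref{lem.trace} to both rings, we get
\begin{equation} \label{eq.alpha}
\alpha(\xi)=\alpha'(\epsilon')=-\ell'.
\end{equation}

Put $Z=\HH^0(\Gamma)$. By Corollary \ref{cor.low} for $R'$, the eigenvalues of $\epsilon'$ on $Z$ are nonnegative integers, the eigenvalue $0$ has multiplicity $1$, and the eigenvalue $1$ has multiplicity $n'$.
The same therefore holds for $\xi$.
By Corollary \ref{cor.low} for $R$, we have $Z_0=k$ and $Z_1=R_1$. Since $\xi$ kills $Z_0$, its eigenvalues on $R_1$ are positive integers.
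So its eigenvalues on $R_j$ are at least $j$.

The space $N_{d-1}$ is a subquotient of $\omega^{-1}\otimes\fm^{\otimes(d-1)}$. By Lemma \ref{lem.trace} (1) and (\ref{eq.alpha}), the eigenvalues of $\xi$ on it are at least
$$d-1-\ell'=r'-1\geq2.$$
It follows from (\ref{eq.zero}) that the eigenvalue $1$ of $\xi$ on $Z$ occurs only in $Z_1$.
Hence $n'\leq n$, with equality if and only if $\xi$ is the identity on $R_1$.
Once $d=d'$ is known, this argument is symmetric in $R$ and $R'$, so $n=n'$. Therefore $\xi=\epsilon$, and $\ell=\ell'$ by (\ref{eq.alpha}).

We now know that $\epsilon'$ acts on $Z_{\geq j}/Z_{>j}$ as multiplication by $j$.
So its eigenspace for the eigenvalue $j$ is contained in $Z_{\geq j}$, and projects isomorphically onto $Z_j$.
These projections are compatible with products, and they give the required isomorphism of graded algebras.
\end{proof}

\subsection{Recovering the Ring}

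We put $\fd=\ker(\rho:R\to\HH^0(\Gamma))$, so that $\fd\subset R_{\geq r}$.

\begin{lemma} \label{lem.Jac}
If $R=S/(f_1,\dots,f_c)$ is a complete intersection, then $\fd$ is generated by the $c\times c$ minors of the Jacobian matrix $(\partial f_i/\partial x_j)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm.les}, $\fd$ is the image of an $R$-linear map $\tau:\HH_d(R)(\ell)\to R$ of weight $0$. This map is nonzero, because $\HH^0(\Gamma)$ is finite dimensional.
In characteristic $0$, the module $\Omega^d_R$ is a direct summand of $\HH_d(R)$. The complement is torsion by the Hochschild-Kostant-Rosenberg theorem, so it is killed by $\tau$.

There is a map $\Omega^d_R(\ell)\to R$ of weight $0$ which sends $dx_{i_1}\wedge\dots\wedge dx_{i_d}$ to the complementary minor, with a suitable sign.
It is an isomorphism away from $\fm$. Since $R$ is normal, it generates $\uHom_R(\Omega^d_R(\ell),R)$.
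Hence the restriction of $\tau$ to $\Omega^d_R(\ell)$ is a nonzero scalar multiple of this map.
\end{proof}

\begin{theorem} \label{thm.main}
Let $R$ and $R'$ be homogeneous rings as in Setting \ref{set} with $r,r'\geq3$, and assume that $R$ is not a hypersurface.
Suppose that $\uCM(\widehat R)$ and $\uCM(\widehat{R'})$ are dg equivalent.
Then $d=d'$, $r=r'$, and $R/R_{\geq r}\cong R'/R'_{\geq r}$.
Moreover, $R\cong R'$ as graded algebras in each of the following cases.
\begin{enumerate}
\item $R$ is a complete intersection.
\item $\Proj R$ is not a divisor in a variety of minimal degree.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{cor.low}, the subalgebra of $\HH^0(\Gamma)$ generated in weight $1$ is $R/\fd$.
So Proposition \ref{prop.grading} gives $d=d'$, $r=r'$ and $R/\fd\cong R'/\fd'$.
This proves the first assertion, and it allows us to write $R'=S/I'$ with the same $S$ and with $I_j=I'_j$ for $j<r$.

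If $I$ is generated in degrees less than $r$, then $I\subset I'$. Both ideals are prime of the same height, so $I=I'$.
By Lemma \ref{lem.deg}, it only remains to treat the case $I=(q,f)$ with $\deg q=2$ and $\deg f=r$.

In this case, we argue as in the theorem of Mather and Yau \cite{MY}.
The ring $R'$ is Gorenstein of codimension $2$, so it is a complete intersection. Since $q\in I'$ and $r'=r$, we have $I'=(q,f')$ with $\deg f'=r$.
Choose coordinates such that $q=x_1^2+\dots+x_p^2$.
The vector fields
$$\frac{\partial q}{\partial x_i}\frac{\partial}{\partial x_j}-\frac{\partial q}{\partial x_j}\frac{\partial}{\partial x_i}$$
together with $\epsilon$ span the Lie algebra $\mathfrak s$ of an algebraic subgroup $H\leq\operatorname{GL}(S_1)$ which preserves the line $kq$.
Explicitly, $H$ is generated by the scalars, the special orthogonal group of $x_1,\dots,x_p$, and the substitutions $x_j\mapsto x_j+ax_i$ for $i\leq p<j$.

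Regard $f$ and $f'$ as elements of the representation $(S/(q))_r$ of $H$.
By Lemma \ref{lem.Jac}, the kernel of $(S/(q))_r\to(R/\fd)_r$ is $\mathfrak sf$, and similarly for $R'$. Hence $\mathfrak sf=\mathfrak sf'=:W$.
Put $f_t=(1-t)f+tf'$. Then $\mathfrak sf_t\subset W$, and equality holds on a Zariski open set of parameters containing $0$ and $1$.
On this set, the orbits of the $f_t$ have constant dimension, and the tangent vector $f'-f\in W$ is tangent to each of them.
By Mather's lemma \cite[Lemma 3.1]{Ma}, $f$ and $f'$ lie in the same $H$-orbit. Therefore $R\cong R'$.
\end{proof}

\section{Examples}

In this last section, we illustrate the results and the role of their hypotheses.

\begin{example}
Let $X\subset\PP^{n-1}$ be a smooth complete intersection of $c\geq3$ quadrics, of positive dimension. Then $r=c$ and $\ell=n-2c$.
By Theorem \ref{thm.main}, two such varieties are projectively equivalent if and only if the stable categories of their cones are dg equivalent.
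If $0<2\ell<c$, then by Corollary \ref{cor.Fano} the category $\Ku(X)$ alone determines $X$ among the intersections of the same type.
\end{example}

\begin{example}
Let $k={\mathbb C}$, and let $X$ be a K3 surface of degree $12$ and Picard number one.
It has a Fourier-Mukai partner $X'\not\cong X$ of the same degree \cite{Og}.
The coordinate rings $R$ and $R'$ are defined by quadrics, and have $\ell=0$ and $r=3$.
By \cite{O},
$$\uCM^{\ZZ}(R)\cong\cD^b(\coh X)\cong\cD^b(\coh X')\cong\uCM^{\ZZ}(R').$$
So compatibility with the shift cannot be dropped from Theorem \ref{thm.gr} (1).
On the other hand, the proof of Theorem \ref{thm.main} applies to any ring defined in degrees less than $r$, so the ungraded categories $\uCM(\widehat R)$ and $\uCM(\widehat{R'})$ are not dg equivalent.
\end{example}

\begin{example}
Let $G\leq\SL(d,k)$ be the group of scalar matrices of order $m$, where $m\geq2$ divides $d$.
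Then $R=k[x_1,\dots,x_d]^G$ is homogeneous and defined by quadrics, with $\ell=d/m$ and $r=d-d/m$.
We have $r\geq3$ except for $(d,m)=(2,2),(3,3),(4,2)$.
Outside these cases, $\uCM(\widehat R)$ determines $R$ among all homogeneous Gorenstein isolated singularities of regularity at least $3$.

The case $(d,m)=(3,3)$, where $r=2$, shows that the range of bijectivity in Corollary \ref{cor.low} cannot be enlarged.
Here $\uCM^{\ZZ}(R)\cong\cD^b(\fmod\Lambda)$, where $\Lambda$ is the path algebra of the Kronecker quiver with three arrows (see \cite{IT}, \cite{KMV}).
The Serre functor is $(-1)[2]$, so $(1)=\tau^{-1}[1]$, where $\tau$ is the Auslander-Reiten translation.
Thus $Z(R)_1=\HH^1(\Lambda,\tau^{-1}\Lambda)$, and $\HH^0(\Lambda,\tau^{-1}\Lambda)=0$ by Theorem \ref{thm.les} and (\ref{eq.N}).
For the consecutive preprojective modules $P_1,P_2,P_3,P_4$, the spaces $\Hom(P_1,P_i)$ have dimensions $1,3,8,21$.
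The standard bimodule resolution of $\Lambda$ therefore gives
$$\dim Z(R)_1=3\cdot21-2\cdot8=47,$$
whereas $\dim R_1=10$.
\end{example}

\begin{thebibliography}{KMV}

\bibitem[AR]{AR} M. Auslander and I. Reiten, \emph{Almost split sequences for $\ZZ$-graded rings}, Lecture Notes in Math. 1273, Springer, 1987, 232--243.

\bibitem[Av]{Av} L. L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[AV]{AV} L. L. Avramov and M. Vigu\'e-Poirrier, \emph{Hochschild homology criteria for smoothness}, Internat. Math. Res. Notices (1992), no. 1, 17--25.

\bibitem[B]{B} R.-O. Buchweitz, \emph{Maximal Cohen-Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

\bibitem[De]{De} H. Derksen, \emph{Degree bounds for syzygies of invariants}, Adv. Math. 185 (2004), 207--214.

\bibitem[Dr]{Dr} V. Drinfeld, \emph{DG quotients of DG categories}, J. Algebra 272 (2004), 643--691.

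\bibitem[DGI]{DGI} W. G. Dwyer, J. P. C. Greenlees and S. Iyengar, \emph{Duality in algebra and topology}, Adv. Math. 200 (2006), 357--402.

\bibitem[Gr]{Gr} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984), 125--171.

\bibitem[HI]{HI} N. Hanihara and O. Iyama, \emph{Enhanced Auslander-Reiten duality and Morita theorem for singularity categories}, arXiv:2209.14090.

\bibitem[HK]{HK} Z. Hua and B. Keller, \emph{Cluster categories and rational curves}, Geom. Topol. 28 (2024).

\bibitem[HR]{HR} D. Huybrechts and J. V. Rennemo, \emph{Hochschild cohomology versus the Jacobian ring and the Torelli theorem for cubic fourfolds}, Algebr. Geom. 6 (2019), 76--99.

\bibitem[IT]{IT} O. Iyama and R. Takahashi, \emph{Tilting and cluster tilting for quotient singularities}, Math. Ann. 356 (2013), 1065--1105.

\bibitem[JLZ]{JLZ} A. Jacovskis, Z. Liu and S. Zhang, \emph{Brill-Noether theory for Kuznetsov components and refined categorical Torelli theorems for index one Fano threefolds}, arXiv:2207.01021.

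\bibitem[Ka1]{Ka1} M. Kalck, \emph{Classifying dg categories of matrix factorizations}, arXiv:2108.03292.

\bibitem[Ka2]{Ka2} M. Kalck, \emph{A new equivalence between singularity categories of commutative algebras}, Adv. Math. 390 (2021).

\bibitem[Ke1]{Ke1} B. Keller, \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.

\bibitem[Ke2]{Ke2} B. Keller, \emph{Singular Hochschild cohomology via the singularity category}, C. R. Math. Acad. Sci. Paris 356 (2018), 1106--1111.

\bibitem[KMV]{KMV} B. Keller, D. Murfet and M. Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011), 591--612.

\bibitem[Kn]{Kn} H. Kn\"orrer, \emph{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987), 153--164.

\bibitem[Ku]{Ku} A. Kuznetsov, \emph{Height of exceptional collections and Hochschild cohomology of quasiphantom categories}, J. Reine Angew. Math. 708 (2015), 213--243.

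\bibitem[LZ]{LZ} X. Lin and S. Zhang, \emph{Serre algebra, matrix factorizations and categorical Torelli theorem for hypersurfaces}, Math. Ann. 391 (2025).

\bibitem[Lu]{Lu} V. A. Lunts, \emph{Categorical resolution of singularities}, J. Algebra 323 (2010), 2977--3003.

\bibitem[Ma]{Ma} J. N. Mather, \emph{Stability of $C^\infty$ mappings IV}, Publ. Math. Inst. Hautes \'Etudes Sci. 37 (1969), 223--248.

\bibitem[MY]{MY} J. N. Mather and S. S.-T. Yau, \emph{Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. 69 (1982), 243--251.

\bibitem[MU]{MU} I. Mori and K. Ueyama, \emph{Stable categories of graded maximal Cohen-Macaulay modules over noncommutative quotient singularities}, Adv. Math. 297 (2016), 54--92.

\bibitem[Og]{Og} K. Oguiso, \emph{K3 surfaces via almost-primes}, Math. Res. Lett. 9 (2002), 47--63.

\bibitem[O]{O} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, Progr. Math. 270, Birkh\"auser, 2009, 503--531.

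\bibitem[P]{P} D. Pirozhkov, \emph{Categorical Torelli theorem for hypersurfaces}, Bull. Lond. Math. Soc. 56 (2024).

\end{thebibliography}

\end{document}
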